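\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Sticky Furstenberg sets with uniformly perfect fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that $E\subseteq\R^n$ contains, on a line in each direction, an Ahlfors regular set of dimension $\alpha>0$, for instance a copy of the middle thirds Cantor set. We prove that if the lines form a sticky family, then $\dim_H(E)\ge n-1+\alpha$. This is sharp for all $n$ and $\alpha$. It is a special case of a sharp Furstenberg estimate for an \emph{arbitrary} analytic one-parameter family of linear maps, in which the fibers carry uniformly perfect measures and the set of curves has equal Hausdorff and packing dimensions. No curvature or transversality is assumed. As a consequence, for such sets Marstrand's projection theorem holds for every uniformly perfect measure on every analytic curve of projections that is not contained in a pencil.
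\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper is about the size of sets that contain a fractal piece of a line in every direction. The classical notion is the following.

\begin{definition}
Let $0<\alpha\le1$. A set $E\subseteq\R^n$ is an \emph{$F_\alpha$-set} if every direction $e$ has a unit segment $\ell_e$ parallel to it with $\dim_H(E\cap\ell_e)\ge\alpha$.
\end{definition}

In the plane, Wolff \cite{wol} constructed $F_\alpha$-sets of dimension at most $\frac{1+3\alpha}2$. Molter and Rela \cite{mr} carried the construction down to fibers of logarithmic size, where it gives dimension $\frac12$. Ren and Wang \cite{rw}, building on \cite{os23}, proved that Wolff's value is optimal. In $\R^n$ the expected value is $\frac{n-1}2+\frac{n+1}2\alpha$ (see \cite{zha}).

The fibers in these constructions are sets of well approximable numbers, and they have enormous gaps. One may ask whether the gaps are needed. If they are, then fibers such as the middle thirds Cantor set should force the largest conceivable bound, $n-1+\alpha$. This is a fractal form of the Kakeya conjecture.

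\subsection{Uniformly perfect fibers}

\begin{definition}
A Borel probability measure $\nu$ on a line is \emph{$(C,\beta)$-perfect} if
\begin{equation}\label{eq:perfect}
\nu(B(t,r))\le C(r/R)^\beta\,\nu(B(t,R))\qquad(t\in\operatorname{supp}\nu,\ 0<r\le R\le1),
\end{equation}
and \emph{uniformly perfect} if this holds for some $C,\beta>0$. It is \emph{$\alpha$-Frostman} if $\nu(B(t,r))/r^\alpha$ is bounded.

A set $E\subseteq\R^n$ is a \emph{$P_\alpha$-set} if every direction $e$ has a unit segment $\ell_e$ parallel to it, and a uniformly perfect $\alpha$-Frostman measure on $\ell_e$ that gives $E$ positive outer measure. It is \emph{sticky} if the segments can be chosen so that the lines containing them form a set of packing dimension $n-1$.
\end{definition}

Normalized Hausdorff measure on an Ahlfors $\alpha$-regular set has both of the required properties. The notion of stickiness is that of Wang and Zahl \cite{wz1}.

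\begin{theorem}\label{thm:lines}
For all $n\ge2$ and $0<\alpha\le1$, every sticky $P_\alpha$-set $E\subseteq\R^n$ satisfies $\dim_H(E)\ge n-1+\alpha$. This bound is attained.
\end{theorem}

For $n=2$ this is a recent theorem of Orponen and Shmerkin \cite{os26}, and Cohen, Shmerkin, Wang and Zakharov \cite{cswz} removed stickiness from it. For $\alpha=1$ it is the sticky Kakeya problem, solved for $n=3$ in \cite{wz1}. The full Kakeya conjecture is now known, by \cite{wz2} for $n=3$ and by OpenAI's proof of local smoothing for all $n$ (see the exposition \cite{xw}). However, even the Kakeya maximal estimate gives only $\dim_H(E)\ge n\alpha$ here. Our proof uses none of these results.

\subsection{Analytic families. Statement of the main result}

Fix linear maps $\pi_t:\R^D\to\R^d$ that depend real analytically on $t$ in a neighborhood of a compact interval $T$. Each $x\in\R^D$ determines a curve $t\mapsto(t,\pi_tx)$. Straight lines correspond to $\pi_t(a,b)=a+tb$. For subspaces $U\subseteq\R^D$ and $0\le\sigma\le D$, put
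\[
\rk(U)=\max_{t\in T}\dim\pi_tU,\qquad
\Phi(\sigma)=\min_U\big\{\rk(U)+(\sigma-\dim U)_+\big\}.
\]
A linear map $\rho:\R^D\to\R^d$ is \emph{dominated} by the family if, for each $j$, the exterior power $\wedge^j\rho$ is a linear combination of the maps $\wedge^j\pi_t$. Each $\pi_t$ is dominated. For straight lines so is the slope $\rho(a,b)=b$, because $\wedge^j\rho$ is the leading coefficient of the polynomial $\wedge^j\pi_t$.

\begin{theorem}\label{thm:main}
Let $\LL\subseteq\R^D$ be nonempty, let $E\subseteq\R^{1+d}$, and fix $C,\beta>0$. Suppose that for each $x\in\LL$ the set $\{t:(t,\pi_tx)\in E\}$ has positive outer measure for some $(C,\beta)$-perfect $\alpha$-Frostman measure $\nu_x$ on $T$.
\begin{itemize}
\item[(i)] If $\dim_H(\LL)=\dim_P(\LL)=\sigma$, then $\dim_H(E)\ge\alpha+\Phi(\sigma)$.
\item[(ii)] If $\dim_H(\rho\LL)=\dim_P(\LL)=\sigma$ for some dominated $\rho$, then $\dim_H(E)\ge\alpha+\sigma$.
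\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:proj}
Let $\LL\subseteq\R^D$ be a Borel set with $\dim_H(\LL)=\dim_P(\LL)=\sigma$, and let $\nu$ be a uniformly perfect measure on $T$. Then $\dim_H(\pi_t\LL)\ge\Phi(\sigma)$ for $\nu$-almost every $t$.
\end{theorem}

The function $\Phi$ is optimal for \emph{every} family and every $\sigma$ (Example \ref{ex:sharp}). If the family lies in no pencil, that is, if $\rk(U)=\min\{\dim U,d\}$ for all $U$, then $\Phi(\sigma)=\min\{\sigma,d\}$. In that case Theorem \ref{thm:proj} gives the dimension predicted by Marstrand's theorem, however small the dimension of $\nu$ is.

The closest earlier work is \cite{os26,cswz}. Those papers allow many parameters, and \cite{cswz} allows arbitrary sets $\LL$, but they require the family of planes to be \emph{spread-out}: at most scales it must avoid the tangent hyperplanes of all pencils. This fails for straight lines when $n\ge3$, since the matrices $t\cdot\mathrm{Id}$ lie in such a hyperplane. Length measure on non-degenerate curves is treated in \cite{ggw}. As noted in \cite{cswz}, much less was known in the intermediate ranks $1<d<D-1$.

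In the proof we choose a configuration, together with a subspace $U$ depending on $t$, for which $\pi_t$ compresses the part of $\LL$ along $U$ as much as possible. Submodularity of entropy makes $U$ an almost Lipschitz function of $t$. A sum-product lemma then shows that $U$ has zero derivative, and this forces $t$ to be a generic parameter for $U$.

Several ideas are borrowed. Extremal subspaces of submodular functions play a similar part in Diophantine approximation \cite{km,abrs}. The localization is the method of local entropy averages \cite{hs}. The extraction of a product structure from an extremal configuration follows \cite{os23,os26}. The sum-product lemma adapts the argument of Edgar and Miller \cite{em} for Borel subrings of $\R$. Apart from standard facts, the only results used without proof are Hochman's inverse theorem and the entropy form of the Balog--Szemer\'edi--Gowers theorem.

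Section \ref{sec:reduction} reduces the three theorems to an entropy inequality. Section \ref{sec:extremal} proves that inequality, assuming the sum-product lemma, and Section \ref{sec:lemma} proves the lemma. We write $A\lesssim B$ for an inequality up to a constant that does not depend on the scale, $\mathbb B$ for the unit ball, and $\pr_U$ for the orthogonal projection onto $U$. Logarithms are in base $2$.

\section{Reduction to an entropy inequality}\label{sec:reduction}

We work with sequences of random variables indexed by $N\to\infty$, put $\delta=2^{-N}$, and pass to subsequences freely. An event is \emph{typical} if its probability tends to $1$. A parameter tends to its limit \emph{slowly} if it is chosen as a function of $N$ by a diagonal argument.

For a vector $y$, let $y_r$ be the corner of the dyadic cube of side $2^{-\lfloor rN\rfloor}$ that contains $y$. Exponents $r$ are rational. Entropy $H$ and mutual information $I$ are always \emph{divided by $\log(1/\delta)$}. Inside an entropy, a vector expression $y$ such as $\pi_tx$ stands for $y_1$, but the variables $\Xi,t,\nu,\Lambda,U,Z$ below are not rounded. Moving a vector by $\delta^{1-o(1)}$ changes entropies by $o(1)$. Variables are \emph{almost independent} if their joint entropy is the sum of their entropies up to $o(1)$.

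Fix $\sigma,C,\beta$, and let $m_0$ be large in terms of $C$ and $\beta$.

\begin{definition}\label{def:conf}
A \emph{configuration} is a sequence of random tuples $(\Xi,x,t,\nu)$, where $x\in[0,1)^D\cap\delta\Z^D$, $t\in T$, and $\nu$ is a probability measure on $\R$. All entropies are conditioned on $\Xi$. Let $J_j$ be the interval of length $2^{-j}$ that contains $t$, in a dyadic grid translated by a function of $\Xi$. We require, for all $0<r\le1$ and $m\ge m_0$:
\begin{itemize}
\item[(C1)] $-\frac1N\log\PP(x_r\mid\Xi)\to\sigma r$ in $L^1$;
\item[(C2)] $I(t;x)=o(1)$;
\item[(C3)] $-\frac1N\EE\log\nu(J_N)\le H(J_N\mid\nu,x)+o(1)$;
\item[(C4)] typically, at most $rN/m$ of the integers $0\le j\le rN-m$ satisfy $\nu(J_{j+m})>2^{-\beta m/3}\nu(J_j)$.
\end{itemize}
In case (ii) of Theorem \ref{thm:main} we also require
\begin{itemize}
\item[(C5)] $H(x_r\mid(\rho x)_r)=o(1)$.
\end{itemize}
\end{definition}

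Condition (C3) says that the conditional law of $J_N$ has mean relative entropy $o(N)$ with respect to $\nu$. Put $\Phi_*=\Phi(\sigma)$ in case (i) and $\Phi_*=\sigma$ in case (ii). The following theorem is proved in Section \ref{sec:extremal}.

\begin{theorem}\label{thm:local}
Every configuration satisfies $H(\pi_tx\mid t)\ge\Phi_*-o(1)$.
\end{theorem}

In a Furstenberg set $t$ may depend heavily on $x$. The next proposition removes this dependence. In case (i), let $\rho$ be the identity for the rest of this section.

\begin{proposition}\label{pro:global}
For each $\kappa<\Phi_*$ there is $\e>0$ such that the following holds for large $N$. Let $(x,t)$ be a random point of $[0,1)^D\times T$ such that:
\begin{itemize}
\item[(a)] the law of $t$ given $x$ has mean relative entropy at most $\e N$ with respect to a $(C,\beta)$-perfect measure $\nu_x$;
\item[(b)] for $0\le j\le N$, the values of $x$ lie in $2^{\sigma j+\e N}$ dyadic cubes of side $2^{-j}$, and $\PP(\rho x\in B(y,2^{-j}))\le2^{-\sigma j+\e N}$ for all $y$.
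\end{itemize}
Then $I(x;(t,\pi_tx)_1)>\kappa$.
\end{proposition}

\begin{proof}
Take a sequence of counterexamples with $\e\to0$ and $N\to\infty$. Let $M\to\infty$ slowly and put $N'=\lfloor N/M\rfloor$, so that $\e N=o(N')$. Translate the grid for $t$ by an independent uniform $\zeta\in[0,1]$, on which we condition throughout. Let $\mathcal Q_i$ be the dyadic cube of side $2^{-iN'}$ that contains $x$. Choose $i$ uniformly in $\{0,\dots,M-1\}$ and put $\Xi=(\zeta,i,\mathcal Q_i)$. Let $x'$ be the position of $\mathcal Q_{i+1}$ in $\mathcal Q_i$, rescaled to the unit cube. Let $t'$ be a point of $J_{N'}\cap T$ determined by $J_{N'}$. We check that $(\Xi,x',t',\nu_x)$ is a configuration at scale $2^{-N'}$.

By (b), minus the logarithm of the probability of the $2^{-j}$-cube of $x$ is at least $\sigma j-\e N-O(1)$, and its mean is at most $\sigma j+\e N$. This gives (C1). The same lower bound for $\rho x$ gives (C5). By the chain rule, $\sum_iI(t';\mathcal Q_{i+1}\mid\mathcal Q_i)\le H(t')$. Since $t'$ carries $N'+O(1)$ bits and $M\to\infty$, (C2) follows. Condition (C3) follows from (a) by data processing. If $t$ is farther than $2^{-j-m/2}$ from the endpoints of $J_j$, then \eqref{eq:perfect} gives $\nu_x(J_{j+m})\le2^{-\beta m/3}\nu_x(J_j)$. By the ergodic theorem for the doubling map, applied to $t-\zeta$, the proportion of other $j$ tends in probability to $2^{1-m/2}<1/m$. This is (C4).

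Given $\mathcal Q_i$ and $J_N$, the vector $\pi_tx$ is known at scale $2^{-iN'}$, and its next $N'$ digits determine $\pi_{t'}x'$, in both cases up to $O(1)$ choices. Replacing the conditioning on $J_N$ by that on $t'$ costs at most $I(J_N;\mathcal Q_{i+1}\mid\mathcal Q_i,t')$. These costs add up to at most $I(J_N;x)$. Therefore
\[
H(\pi_{t'}x'\mid t',\Xi)\le H(\pi_tx\mid J_N)+I(J_N;x)+o(1)\le\kappa+o(1),
\]
where the left side is taken at scale $2^{-N'}$. This contradicts Theorem \ref{thm:local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\dim_H(E)<\alpha+\kappa'$, where $\kappa'<\kappa<\Phi_*$. Take $\e$ from Proposition \ref{pro:global}, and put $\e'=\e/2$. We may assume $\sigma>\e'$, since the case $\sigma=0$ is trivial. After a countable decomposition, $\LL$ lies in a unit cube, has upper box dimension less than $\sigma+\e'$, and satisfies $\dim_H(\rho\LL)>\sigma-\e'$. We may also assume that the Frostman constants are bounded above and the outer measures in the hypothesis are bounded below. A map $(t,y)\mapsto(t,y-\pi_tx_0)$ allows us to take the cube to be $[0,1)^D$.

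For large $N_1$, cover $E$ by sets $E_N$, $N\ge N_1$, each made of at most $2^{(\alpha+\kappa')N}$ dyadic cubes of side $2^{-N}$. Each $x\in\LL$ belongs to one of the sets
\[
\LL_N=\{x\in\LL:\nu_x\{t:(t,\pi_tx)\in E_N\}\ge N^{-2}\}.
\]
So for some $N$ the $(\sigma-\e')$-dimensional Hausdorff content of $\rho\LL_N$ is at least $N^{-2}$. Apply Frostman's lemma to the union of the closed $\delta$-cubes that meet $\rho\LL_N$, and choose one point of $\LL_N$ above each cube. We obtain a finitely valued random $x\in\LL_N$ satisfying (b). Given $x$, choose $t$ according to $\nu_x$ conditioned on $(t,\pi_tx)\in E_N$. Then (a) holds, and
\[
I(x;(t,\pi_tx)_1)\le\alpha+\kappa'-H(t_1\mid x)\le\kappa'+o(1),
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proj}]
Suppose that $\dim_H(\pi_t\LL)<\kappa'<\kappa<\Phi(\sigma)$ for all $t$ in a set of positive outer measure. With $\e'$ as above, Frostman's lemma gives a $(\sigma-\e')$-Frostman probability measure $\mu$ on a compact subset of $\LL$ of upper box dimension less than $\sigma+\e'$.

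By the same pigeonholing, there are arbitrarily large $N$ and sets $T_N$ of outer measure at least $N^{-2}$ with this property: for $s\in T_N$, some Borel set $\LL_s$ with $\mu(\LL_s)\ge N^{-2}$ is mapped by $\pi_s$ into $2^{\kappa'N}$ cubes of side $\delta$. Select one $s\in T_N$ in each dyadic $\delta$-interval that meets $T_N$. Choose $t$ according to $\nu$ conditioned on the union of these intervals, and then $x$ according to $\mu$ conditioned on the corresponding $\LL_s$. The law of $(x,t)$ is at most $N^4\,\mu\times\nu$. Hence (a) and (b) hold and $I(x;t)=o(1)$. Thus $I(x;(t,\pi_tx)_1)\le\kappa'+o(1)$, contradicting Proposition \ref{pro:global}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lines}]
Write the lines as $(t,a+tb)$ where possible, and transfer the measures to the variable $t$. There is a bounded set of slopes $b$, of positive outer measure, for which $C$, $\beta$ and $T$ can be chosen uniformly. Apply Theorem \ref{thm:main}(ii) with $\rho(a,b)=b$ and $\sigma=n-1$. Sharpness is shown next.
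\end{proof}

\begin{example}\label{ex:sharp}
Let $\mathcal C\subset[1,2]$ be compact and Ahlfors $\alpha$-regular. Then $\{y\in\R^n:|y|\in\mathcal C\}$ is a sticky $P_\alpha$-set of dimension $n-1+\alpha$.

For a general family, let $U$ attain the minimum in $\Phi(\sigma)$. If $\sigma\le\dim U$, let $\LL$ be a compact Ahlfors $\sigma$-regular subset of $U$. Otherwise let $\LL$ be the product of $U\cap\mathbb B$ and a compact Ahlfors regular subset of $U^\perp$ of dimension $\sigma-\dim U$. Every $\pi_t\LL$ is covered by $O(\delta^{-\Phi(\sigma)})$ balls of radius $\delta$. So Theorem \ref{thm:proj} is sharp. Placing $\mathcal C$ in $T$ and taking $E=\bigcup_{t\in\mathcal C}\{t\}\times\pi_t\LL$ shows that Theorem \ref{thm:main}(i) is sharp too.
\end{example}

\section{Extremal configurations}\label{sec:extremal}

In this section we prove Theorem \ref{thm:local}. We first state the sum-product lemma on which the proof rests. As before, every entropy is conditioned on a variable $\Xi$.

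A sequence of uniformly bounded random numbers $\tau\in\delta\Z$ is \emph{filling} if, whenever $I(Z;\tau)=o(1)$ and $\tau^1,\tau^2,\dots$ are conditionally independent copies of $\tau$ given $(\Xi,Z)$,
\[
\lim_{l\to\infty}\ \liminf_{N\to\infty}H(\tau^1+\dots+\tau^l\mid Z)=1 .
\]
Taking for $Z$ the indicator of $|\tau|\le\delta^r$, we see that a filling sequence typically has $|\tau|\ge\delta^{o(1)}$.

\begin{lemma}\label{lem:key}
Let $K\subseteq\R^k$ be a subspace of codimension $p$ and $Q\subseteq\R^q$ a subspace of dimension $e\ge1$. Let $\iota:K\to Q$ be linear and onto, with its $e$ singular values between $\delta^{o(1)}$ and $O(1)$. These may depend on $\Xi$. Let $X\in\R^q$, $b\in\R^k$, $\theta\in\R^{q\times k}$ and $\tau\in\R$ be random, with entries in $\delta\Z$, and suppose that $|b|,|\tau|\lesssim1$, that $|X|,|\theta|\le\delta^{-o(1)}$, and that
\begin{equation}\label{eq:corner}
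|\theta y-\tau\,\iota y|\le\delta^{1-o(1)}|y|\qquad(y\in K).
\end{equation}
Assume:
\begin{itemize}
\item[(H1)] $X$, $b$ and $(\theta,\tau)$ are almost independent, and $H(X+\theta b\mid\theta,\tau)\le H(X)+o(1)$;
\item[(H2)] $H(\pr_{K^\perp}b)\ge p-o(1)$;
\item[(H3)] if $I(Z;b)=o(1)$, if $\xi=\xi(\Xi,Z)$ is always zero or a unit vector, and if $H((\xi\cdot b)_r\mid Z)=o(1)$ for some $0<r\le1$, then $\PP(\xi\ne0)\to0$;
\item[(H4)] $\tau$ is filling.
\end{itemize}
Then $H(X\mid\pr_{Q^\perp}X)\ge e-o(1)$.
\end{lemma}

\begin{remark}
The proof is deferred to Section \ref{sec:lemma}. The difficulty is that we know how $\theta$ acts only on $K$, while the values of $b$ may form an irregular graph over $K^\perp$, with no differences in $K$ at all.
\end{remark}

A \emph{body} is a symmetric convex set $\Lambda$ with $\delta\mathbb B\subseteq\Lambda\subseteq\mathbb B$ in $\R^D$. By John's theorem there is a lattice tiling by boxes comparable to $\Lambda$; let $[x]_\Lambda$ be the tile that contains $x$. A \emph{marked configuration} is a configuration together with a random body such that $I(t,\Lambda;x)=o(1)$. Writing $|\cdot|_\delta$ for the $\delta$-covering number, put
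\[
\varphi(\Lambda)=H(x\mid t,\Lambda,[x]_\Lambda),\quad
p(\Lambda)=\tfrac1N\EE\log|\pi_t\Lambda|_\delta,\quad
k(\Lambda)=\tfrac1N\EE\log|\Lambda|_\delta .
\]
The \emph{value} of the marked configuration is the limit of $(\varphi-p,\ p,\ -k)$. By a diagonal argument, the set of all values is compact. Let $v$ be its \emph{lexicographic} maximum, and call a marked configuration \emph{extremal} if its value is $v$.

The \emph{window} $[r,r']$ of a marked configuration is the marked configuration at scale $\delta^{r'-r}$ defined as follows. Add $x_r$ to $\Xi$, replace $x$ by $\delta^{-r}(x_{r'}-x_r)$, and keep $t$ and $\nu$. Replace $\Lambda$ by $(\delta^{-r}\Lambda\cap\mathbb B)\vee\delta^{r'-r}\mathbb B$, where $\vee$ denotes the convex hull of the union. Conditions (C1)--(C5) pass to windows. They also survive conditioning on an event of probability bounded below that is determined by $(\Xi,t,\Lambda)$.

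\begin{lemma}\label{lem:stable}
Consider an extremal marked configuration.
\begin{itemize}
\item[(a)] Its windows are extremal. So is its conditioning on an event as above.
\item[(b)] If $\Lambda'$ is another extremal marking and $I(t,\Lambda,\Lambda';x)=o(1)$, then $k(\Lambda\vee\Lambda')=k(\Lambda)+o(1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Partition $[0,1]$ into windows of lengths $\lambda_i$. A symmetric convex set $S$ satisfies $|S|_\delta\sim|S|_{\delta^r}|S\cap\delta^r\mathbb B|_\delta$. This and the chain rule give, in the limit,
\[
\varphi\le\sum\lambda_i\varphi_i,\qquad p\ge\sum\lambda_ip_i,\qquad k=\sum\lambda_ik_i .
\]
Since $\varphi-p$ is maximal, both inequalities are equalities. So $v$ is an average of the values of the windows. These are lexicographically at most $v$, so they all equal $v$. In the same way, $v$ is an average of the values on an event and on its complement. This proves (a).

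Symmetric convex sets satisfy $|S\cap S'|\,|S\vee S'|\sim|S|\,|S'|$. Apply this to the two bodies and to the $\delta$-neighborhoods of their images. With submodularity of entropy we obtain, in the limit,
\begin{align*}
\varphi(\Lambda\cap\Lambda')+\varphi(\Lambda\vee\Lambda')&\ge\varphi(\Lambda)+\varphi(\Lambda'),\\
p(\Lambda\cap\Lambda')+p(\Lambda\vee\Lambda')&\le p(\Lambda)+p(\Lambda'),\\
k(\Lambda\cap\Lambda')+k(\Lambda\vee\Lambda')&=k(\Lambda)+k(\Lambda').
\end{align*}
As before, both new markings have value $v$, and (b) follows.
\end{proof}

From now on $\varphi,p,k$ are the numbers with $v=(\varphi-p,p,-k)$. For a subspace $U$ let $\Lambda_U=(U\cap\mathbb B)\vee\delta\mathbb B$. Write $\dot\pi_t$ for the derivative in $t$. By analyticity and compactness, there is $l_0$ such that every $\wedge^j\pi_s$ is a linear combination of the $\partial_t^l(\wedge^j\pi_t)$, $l\le l_0$, with coefficients bounded uniformly in $s,t\in T$. Call a random quantity \emph{large} if it is always at least $\delta^{o(1)}$, and \emph{small} if it is always at most $\delta$.

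\begin{lemma}\label{lem:normal}
The numbers $p,k$ are integers, and there is an extremal marked configuration with $\Lambda=\Lambda_U$, $\dim U=k$ and $I(t,U;x)=o(1)$, such that:
\begin{itemize}
\item[(a)] The map $\pi_t|_U$ has $p$ large singular values, and the rest are small. Let $U=K^\perp\oplus K$ be the corresponding orthogonal splitting of $U$, and put $P=\pi_tK^\perp$.
\item[(b)] For some fixed $e\ge0$, the map $\pr_{P^\perp}\dot\pi_t|_K$ has $e$ large singular values, and the rest are small. Let $\iota$ be this map with the small singular values replaced by zero, and put $Q=\iota K$.
\item[(c)] With $F(t,U)=\wedge^{p+1}(\pi_t\pr_U)$, each $\|\partial_t^lF(t,U)\|$, $0\le l\le l_0$, is either large or small.
\end{itemize}
\end{lemma}

\begin{proof}
Start with any extremal marked configuration. Choose one of $M$ equal windows at random, adding its index to $\Xi$. With probability at least $1-D/M$, no semiaxis of the John ellipsoid of $\Lambda$ lies in the interior of the corresponding range of scales. The new body is then comparable to $\Lambda_U$, where $U$ is the span of the longer axes. Let $M\to\infty$ slowly.

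Let $s\ge0$ be a bounded function of $(t,U)$. Along a subsequence, $\log s/\log\delta$ converges in law to some $\chi\in[0,\infty]$, and $\PP(0<\chi\le\eta)\to0$ as $\eta\to0$. In the window $[0,\eta]$, with $\eta\to0$ slowly, we therefore typically have $s\ge\delta^{o(1)}$ or $s\le\delta$. Apply this successively to the quantities in (a), (b) and (c). Each time, condition on one of the finitely many patterns that has probability bounded below. Extremality is preserved by Lemma \ref{lem:stable}(a). In particular, $\dim U$ and the number of large singular values in (a) equal $k$ and $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Any configuration can be marked by the body $\{y\in\mathbb B:|\pi_ty|\le\delta\}\vee\delta\mathbb B$. This shows that $\sigma-H(\pi_tx\mid t)\le\varphi-p+o(1)$. It is therefore enough to prove
\begin{equation}\label{eq:goal}
\varphi-p\le\sigma-\Phi_* .
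\end{equation}

We work with the configuration of Lemma \ref{lem:normal}. We may take $N$ even. Put $\Delta=\delta^{1/2}$ and $z=\pr_{U^\perp}x$. All windows are extremal, so by (C1) we have, for $r<r'$,
\begin{equation}\label{eq:linear}
\begin{split}
H(x_{r'}\mid x_r,z_{r'},t,U)&=\varphi\,(r'-r)+o(1),\\
H(z_{r'}\mid x_r,t,U)&=(\sigma-\varphi)(r'-r)+o(1).
\end{split}
\end{equation}

Let $(t',U',\nu')$ be a conditionally independent copy of $(t,U,\nu)$ given $(\Xi,x,J_{N/2})$. Then $|t'-t|\le\Delta$, and
\begin{equation}\label{eq:indep}
I(t,U,t',U';x)\le2I(t,U;x)=o(1).
\end{equation}
Put $\Xi_1=(\Xi,t,U,z_{1/2})$, and let $\tau$ be $(t'-t)/\Delta$ rounded to $\Delta\Z$.

\begin{claim}\label{cl:filling}
At scale $\Delta$, and given $\Xi_1$, the variable $\tau$ is filling.
\end{claim}

We use Hochman's theorem \cite[Theorem 2.7]{hoc} in the following form. For each $m$ there is $\gamma>0$ with this property. Let $n$ be large, and let $\mu,\lambda$ be probability measures on a fixed bounded interval. Suppose that, at scale $2^{-n}$, the measure $\mu*\lambda$ has fewer than $\gamma n$ more bits of entropy than $\mu$. Then for all but $2n/m$ of the $j\le n$, the conditional entropy of level $j+m$ given level $j$ is either at least $m-2$ bits for $\mu$, or at most $2$ bits for $\lambda$.

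Let $I(Z;\tau\mid\Xi_1)=o(1)$. We may take $\nu'$ conditionally independent of $Z$ given $(\Xi_1,\tau)$. Let $\lambda$ be the law of $t'$ given $(\Xi_1,Z,\nu')$, and let $n=N/2$. By (C3) and the chain rule, the relative entropy of $\lambda$ at scale $\delta$, with respect to $\nu'$ conditioned on $J_{N/2}$, is typically $o(n)$. Fix a large $m$, and apply the chain rule along each residue class modulo $m$. For all but $o(n)$ levels $j\in[N/2,N-m]$, the $m$-step conditional entropy of $\lambda$ is within one bit of the $\lambda$-mean of $\log(\nu'(J_j)/\nu'(J_{j+m}))$, the intervals now being those of $t'$. By (C4), it is typically at least $\beta m/7>2$ for all but $7n/m$ levels.

Rescale $J_{N/2}$ to unit length. Hochman's theorem shows that each convolution with $\lambda$ adds $\gamma n$ bits, until $(1-O(1/m))n$ bits are reached. Since $m$ is arbitrary, the sums have entropy tending to $1$ when the copies are independent given $(\Xi_1,Z,\nu')$. The lower bounds on the $m$-step entropies also hold for the law of $t'$ given $(\Xi_1,Z)$ alone, with other constants, because conditional entropy is concave. The same argument for that law proves the claim.

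\begin{claim}\label{cl:rigid}
Let $r\in\{\frac12,1\}$. If the $(p+1)$-th singular value of $\pi_t|_{U'}$ is at most $\delta^{r-o(1)}$, then typically $\dist(U,U')\le\delta^{r-o(1)}$.
\end{claim}

In the window $[0,r]$, mark the configuration with parameter $t$ by $\Lambda_{U'}$. By \eqref{eq:indep}, this marking has the same $\varphi$ and $k$ as $\Lambda_U$. By hypothesis its $p$ is no larger. So it is extremal, and Lemma \ref{lem:stable}(b) applies. The claim follows because
\[
|\Lambda_U\vee\Lambda_{U'}|_{\delta^r}\gtrsim\delta^{-rk}\max\{1,\delta^{-r}\dist(U,U')\}.
\]

\begin{claim}\label{cl:e}
$e=0$.
\end{claim}

Suppose that $e\ge1$. The hypothesis of Claim \ref{cl:rigid} holds for $r=\frac12$, since $|t-t'|\le\Delta$. So typically
\[
U'=\{u+\Delta\theta_0u:u\in U\},\qquad\theta_0:U\to U^\perp,\quad\|\theta_0\|\le\delta^{-o(1)}.
\]
Put $\varpi=\pr_{P^\perp}\pi_t$ and define
\[
b=\pr_Ux,\qquad X_0=(z-z_{1/2})/\Delta,\qquad X=\varpi X_0,\qquad\theta=-\varpi\theta_0 .
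\]
On the atypical event put $\theta=\tau\iota\pr_K$; this affects entropies by $o(1)$. Identify $U$ with $\R^k$ and $P^\perp$ with $\R^q$, and round at scale $\Delta$. We verify the hypotheses of Lemma \ref{lem:key} at scale $\Delta$, given $\Xi_1$.

\emph{Condition \eqref{eq:corner}.} For a unit vector $y\in K$,
\[
\pi_{t'}(y+\Delta\theta_0y)=\Delta(\pi_t\theta_0y+\tau\dot\pi_ty)+O(\delta^{1-o(1)}).
\]
This vector has length at most $\Delta\delta^{-o(1)}$. It lies within $O(\delta)$ of the space $P'$ attached to $(t',U')$, and $\dist(P,P')\le\Delta\delta^{-o(1)}$ by Lemma \ref{lem:normal}(a). So it lies within $\delta^{1-o(1)}$ of $P$. Project onto $P^\perp$ and divide by $\Delta$.

\emph{Condition (H1).} By \eqref{eq:linear}, both $H(z\mid\Xi_1)$ and $H(z\mid\Xi_1,x_{1/2})$ equal $(\sigma-\varphi)/2+o(1)$. With \eqref{eq:indep}, this shows that $X_0$, $b$ and $(t',U')$ have vanishing mutual informations given $\Xi_1$, which gives the almost independence in (H1). The vector
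\[
z'=z-\Delta\theta_0\pr_Ux=z_{1/2}+\Delta(X_0-\theta_0b)+O(\delta^{1-o(1)})
\]
represents $x$ modulo $U'$, and $\Xi_1$ determines it up to an error $\Delta\delta^{-o(1)}$. By \eqref{eq:linear} for $U'$, we have $H(z'\mid\Xi_1,t',U')\le(\sigma-\varphi)/2+o(1)$. Given $b$ as well, its entropy is that of $z$, which is the same number. Hence $I(b;X_0-\theta_0b\mid\Xi_1,t',U')=o(1)$. Applying $\varpi$ cannot increase this information by more than $o(1)$. By \eqref{eq:indep}, we may condition on $(\theta,\tau)$ instead of $(t',U')$. This proves (H1).

\emph{Condition (H2).} In the window $[0,\frac12]$ we have $p(\Lambda_K)=o(1)$, so $\varphi(\Lambda_K)\le\varphi-p+o(1)$. The entropy in (H2) is $\varphi-\varphi(\Lambda_K)+o(1)$.

\emph{Condition (H3).} Let $Z,\xi,r$ be as in (H3). Divide $[0,r/2]$ into windows of length $\eta$. Let $\tilde\xi\in U$ be $\xi$ rounded at scale $\delta^\eta$, and put $U^-=U\cap\tilde\xi^\perp$. Since $H(\tilde\xi\mid t,U)\le D\eta+o(1)$, the chain rule shows that in a random one of these windows the normalized information between $(t,U^-)$ and $x$ is $O(\eta/r)+o(1)$. So $\Lambda_{U^-}$ is a marking if $\eta\to0$ slowly.

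In the window $[s,s+\eta]$, the variables $\Xi_1,Z,x_s$ and $(\xi\cdot b)_{r/2}$ determine $t$, $U^-$ and the tile of $x$, up to $O(1)$ choices. By the assumptions on $Z$ and $\xi$, and then by \eqref{eq:linear},
\[
H(x_{s+\eta}\mid\Xi_1,Z,x_s,(\xi\cdot b)_{r/2})=H(x_{s+\eta}\mid\Xi_1,x_s)+o(1)=\varphi\eta+o(1).
\]
In the limit, therefore, $\varphi(\Lambda_{U^-})\ge\varphi$, $p(\Lambda_{U^-})\le p$ and $k(\Lambda_{U^-})=k-\lim\PP(\xi\ne0)$. Maximality of $v$ gives $\PP(\xi\ne0)\to0$.

Condition (H4) is Claim \ref{cl:filling}. Thus Lemma \ref{lem:key} gives $H(X\mid\pr_{Q^\perp}X,\Xi_1)\ge e-o(1)$ at scale $\Delta$. By (H1) we may also condition on $b$, and hence on $x_{1/2}$. Mark the window $[\frac12,1]$ by
\[
\Lambda^+=\{y\in\mathbb B:\dist(\pi_ty,P+Q)\le\Delta\}\vee\Delta\mathbb B .
\]
Given $(\Xi_1,x_{1/2})$, its tile is equivalent to $\pr_{Q^\perp}X$, and the tile of $\Lambda_U$ is equivalent to $X_0$. So in the limit $\varphi(\Lambda^+)\ge\varphi+e$, while $p(\Lambda^+)\le p+e$. Maximality of the first coordinate of $v$ forces equality in both. This contradicts maximality of the second coordinate, and Claim \ref{cl:e} is proved.

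\medskip
\emph{End of the proof.} Let $K'\subseteq U'$ be the space attached to $(t',U')$, and put $h=t-t'$. Since $e=0$, for $y\in K'$ we can write $\dot\pi_{t'}y=\pi_{t'}u+O(\delta|y|)$, where $u\in U'$ is orthogonal to $K'$, depends linearly on $y$, and has $|u|\le\delta^{-o(1)}|y|$. Taylor's formula gives
\[
|\pi_t(y-hu)|\le\delta^{1-o(1)}|y| .
\]
These vectors $y-hu$ form a subspace of codimension $p$ in $U'$. By Claim \ref{cl:rigid} with $r=1$, typically $\dist(U,U')\le\delta^{1-o(1)}$. On the other hand, by Claim \ref{cl:filling}, typically $|h|=\delta^{1/2+o(1)}$.

We know that $F(t,U)$ is small. Suppose that some $\partial_t^lF(t,U)$ with $l\le l_0$ is large, and take $l$ minimal. Then $\partial_t^{l-1}F$ is small at both $(t,U)$ and $(t',U')$, so
\[
\delta^{o(1)}|h|\lesssim\delta+h^2+\dist(U,U')\le\delta^{1-o(1)},
\]
which is false. So all these derivatives are small, and $\|F(s,U)\|\lesssim\delta$ for \emph{every} $s\in T$.

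In case (i), choose a value of $U$ for each $N$, and let $U_0$ be a limit point. Then $\dim U_0=k$ and $\rk(U_0)\le p$. Since $\varphi\le\min\{\sigma,k\}$,
\[
\varphi-p\le\sigma-(\sigma-k)_+-\rk(U_0)\le\sigma-\Phi(\sigma).
\]
In case (ii), domination gives $\|\wedge^{p+1}(\rho\pr_U)\|\lesssim\delta$. So the $(p+1)$-th singular value of $\rho|_U$ is $O(\delta^r)$, where $r=1/(p+1)$. By \eqref{eq:linear} and (C5),
\[
\varphi r\le H((\rho x)_r\mid z_r,t,U)+o(1)\le pr+o(1).
\]
In both cases \eqref{eq:goal} holds.
\end{proof}

\section{Proof of Lemma \ref{lem:key}}\label{sec:lemma}

We first replace $X$ and $\theta$ by approximate groups. We then use the argument of Edgar and Miller to find sums of values of $b$ on which \eqref{eq:corner} can be used.

\subsection{Approximate groups}

We need the following inequalities for discrete random variables in an abelian group:
\begin{align}
H(A-C)&\le H(A-B)+H(B-C)-H(B\mid A,C),\label{eq:ruzsa}\\
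H(A+B+C)-H(A+B)&\le H(A+C)-H(A).\label{eq:kv}
\end{align}
The first holds for any coupling, because $H(A-B,B-C)\ge H(A-C)+H(B\mid A,C)$. The second, due to Kaimanovich and Vershik, is for independent variables; it is the data processing inequality $I(C;A+B+C)\le I(C;A+C)$.

Say that $G$ has \emph{small doubling} if $H(G\pm G')\le H(G)+o(1)$ for an independent copy $G'$. Say that $G$ \emph{absorbs} $Y$ if $H(G+Y)\le H(G)+o(1)$ when $G$ and $Y$ are taken independent. By \eqref{eq:kv}, adding an independent variable to $G$ preserves absorption. In particular, a sum of independent variables with small doubling has small doubling.

\begin{lemma}\label{lem:absorb}
If $G$ has small doubling and absorbs $Y$ and $Y'$, then it absorbs $Y\pm Y'$, for any coupling of $Y$ and $Y'$.
\end{lemma}

\begin{proof}
Inequality \eqref{eq:ruzsa} for $(G,-G',Y')$ shows that $G$ absorbs $-Y'$. By \eqref{eq:kv}, $H(G+Y-G')\le H(G)+o(1)$. Now apply \eqref{eq:ruzsa} to $(G+Y,G',\mp Y')$.
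\end{proof}

The entropic Balog--Szemer\'edi--Gowers inequality \cite[Lemma A.2]{ggmt} states that, for $Z=A+A'$,
\[
\sum_z\PP(Z=z)\,d[(A\mid Z=z);(A'\mid Z=z)]\le3I(A;A')+2H(Z)-H(A)-H(A').
\]
Here $d[A;B]=H(A-B)-\frac12H(A)-\frac12H(B)$, computed with independent copies. This distance satisfies the triangle inequality by \eqref{eq:ruzsa}, and $A'=z-A$ when $Z=z$. We obtain the following.

\begin{lemma}\label{lem:bsg}
Let $A,A'$ be identically distributed and almost independent, and suppose that $Z=A+A'$ has $H(Z)\le H(A)+o(1)$. Then $I(A;Z)=o(1)$, and $A$ has small doubling conditionally on $Z$.
\end{lemma}

\subsection{Passing to approximate groups}

Assume the hypotheses of Lemma \ref{lem:key}. We regard $\tau$ as one more entry of $\theta$.

\begin{proposition}\label{pro:groups}
There is a copy $b'$ of $b$, almost independent of $b$, and a variable $W$ with $I(W;b,b')=o(1)$, with the following property. Put $a=b-b'$. Given $(\Xi,W)$, there are a vector $G$ and a matrix $\tilde\Theta$, with extra entry $\tilde\tau$, which are independent of each other and of $(b,b')$, and such that:
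\begin{itemize}
\item[(a)] $G$ has small doubling, and $H(G\mid\pr_{Q^\perp}G,W)\le H(X\mid\pr_{Q^\perp}X)+o(1)$;
\item[(b)] $(\tilde\Theta,\tilde\tau)$ has size at most $\delta^{-o(1)}$ and satisfies \eqref{eq:corner}, and $H(\tilde\tau\mid W)\ge1-o(1)$;
\item[(c)] $H(G+\tilde\Theta a\mid a,W)\le H(G\mid W)+o(1)$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $(X',b')$ be a conditionally independent copy of $(X,b)$ given $\theta$ and $(X+\theta b)_1$. Then $X'=X+\theta a+O(\delta)$. By (H1),
\[
H(X,b,b'\mid\theta)=2H(X,b\mid\theta)-H(X+\theta b\mid\theta)+o(1)\ge H(X)+2H(b)-o(1).
\]
So $X,\theta,b,b'$ are almost independent.

\emph{Construction of $G$.} Since $X'$ has the law of $X$, we can iterate the passage from $X$ to $X'$ as a stationary Markov chain $X^0,X^1,\dots$. Let $Y^i$ be the rounded increment $\theta a$ of step $i$, and put $S^l=Y^1+\dots+Y^l=X^l-X^0+O(l\delta)$. By the chain rule, $X^0$ and the triples $(\theta,b,b')$ of any fixed number of steps are almost independent. The limits of $H(S^l)$ are therefore nondecreasing in $l$, and they are at most $q$. Letting $l\to\infty$ slowly, we have $H(S^{2l+1})\le H(S^l)+o(1)$.

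Put $A=S^l$, $Z=S^{2l}$ and $Y=Y^{2l+1}$. From now on $(\theta,b,b')$ denotes the triple of step $2l+1$, which is almost independent of $(A,Z)$. Both $H(Z)$ and $H(A+Y)$ are at most $H(S^{2l+1})+o(1)$. By Lemma \ref{lem:bsg}, $A$ has small doubling given $Z$. Given $(\Xi,Z)$, let $G$ be a copy of $A$ independent of everything else. Inequality \eqref{eq:ruzsa} for $(G,A,-Y)$ gives
\begin{equation}\label{eq:abs}
H(G+\theta a\mid Z)\le H(G\mid Z)+o(1).
\end{equation}
Moreover, up to errors $o(1)$,
\[
H(G\mid\pr_{Q^\perp}G,Z)\le H(A\mid\pr_{Q^\perp}A)=H(X^l\mid\pr_{Q^\perp}X^l,X^0)\le H(X\mid\pr_{Q^\perp}X).
\]

\emph{Construction of $\tilde\Theta$.} Condition on $Z$ throughout. Take copies of $\theta$ that are, given $a$, independent of each other and of $(b,b')$. Let $\Theta$ be the sum of the first $l'$ of them, and $\Theta'$ the sum of the next $l'$. Let $l'\to\infty$ slowly. Then:
\begin{itemize}
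\item $I(\Theta,\Theta';b,b')=o(1)$, since $I(\theta;a)=o(1)$;
\item $H(\Theta+\Theta'\mid a)\le H(\Theta\mid a)+o(1)$, by monotonicity as above;
\item $H(G+\Theta a\mid a)\le H(G)+o(1)$, by \eqref{eq:abs} and \eqref{eq:kv};
\item the extra entry of $\Theta$ has entropy $1-o(1)$, by (H4) applied to $(Z,a)$.
\end{itemize}
Put $Z'=\Theta+\Theta'$. By the first two properties, $I(\Theta;a,Z')=o(1)$, and Lemma \ref{lem:bsg} shows that $\Theta$ has small doubling given $Z'$.

Put $W=(Z,Z')$. Given $(\Xi,W)$, let $\tilde\Theta$ be a copy of $\Theta$ independent of everything else. Properties (a) and (b) are now established. Conditionally on $W$, and up to errors $o(1)$,
\begin{align*}
H(G+\tilde\Theta a\mid a)-H(G)&\le H(G+(\Theta+\tilde\Theta)a\mid a)-H(G)\\
&=I(\Theta+\tilde\Theta\,;\,G+(\Theta+\tilde\Theta)a\mid a)\\
&\le H(\Theta+\tilde\Theta)-H(\Theta\mid G+\Theta a,a).
\end{align*}
In the last step we conditioned the negative term on $\tilde\Theta$. Both terms in the last line equal $H(\Theta)+o(1)$: the first by small doubling, and the second by the first and third properties above. This proves (c).
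\end{proof}

\subsection{The Edgar--Miller argument and the end of the proof}

We use the stability of Cauchy's equation in the following local form.

\begin{lemma}\label{lem:cauchy}
Let $f$ be a bounded real function on a ball $\varrho\mathbb B\subset\R^j$, with $|f(z+z')-f(z)-f(z')|\le\eta$ whenever all three points are in the ball. Then $|f(z)-\lambda\cdot z|\lesssim_j\eta$ on the ball, for some $\lambda\in\R^j$.
\end{lemma}

\begin{proof}
Subtract a linear function so that $f$ vanishes at the point $\varrho$ of each coordinate axis. Let $M$ be the supremum of $|f|$ on the segment $[0,\varrho]$ of one axis. Doubling gives $|f|\le(M+\eta)/2$ on $[0,\varrho/2]$. Comparing $z$ with $\varrho-z$ then gives $M\le(M+\eta)/2+\eta$, so $M\le3\eta$. Negative $z$ are handled by $|f(z)+f(-z)|\le2\eta$. Finally, add the coordinates one at a time.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:key}]
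Apply Proposition \ref{pro:groups}, and fix an integer $m\ge1$ and $0<r<1$. By (H2), $H(\pr_{K^\perp}a\mid W)\ge p-o(1)$. By Markov's inequality, this bound, the small doubling of $G$, and parts (b) and (c) of the proposition hold for each typical value of $(\Xi,W)$, with uniform errors. Fix such a value. Then there is a set $\mathcal A$ of values of $a$, of probability $1-o(1)$, such that uniformly for $a\in\mathcal A$:
\begin{itemize}
\item $G$ absorbs $\tilde\Theta a$;
\item the $\delta$-cube of $\pr_{K^\perp}a$ has probability at most $\delta^{p-o(1)}$.
\end{itemize}

\emph{Covering a ball.} For $w\in[-1,1]^m$ write $w\otimes u=(w_1u,\dots,w_mu)$, and put
\[
\mathcal Y=\mathcal A^m+w\otimes(K^\perp\cap\mathbb B)\subset(\R^k)^m .
\]
Let $\mathbf p$ be the orthogonal projection onto $(K^\perp)^m$. We claim that for some $w$ and some $\varrho=\delta^{o(1)}$, every $z\in(K^\perp)^m$ with $|z|\le\varrho$ has a vector
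\begin{equation}\label{eq:cover}
y(z)\in\mathcal Y-\mathcal Y\qquad\text{with}\qquad|\mathbf py(z)-z|\le C_1\delta ,
\end{equation}
where $C_1$ depends only on $p$ and $m$. This is trivial if $p=0$.

Otherwise, take $m$ independent copies of $a$ conditioned on $\mathcal A$, apply $\mathbf p$, and add an independent uniform point of a $\delta$-cube. The result has a density $g$ with bounded support and $\|g\|_2^2\le\delta^{-o(1)}$. Let $g_w$ be its convolution with the law of $w\otimes u$, where $u$ has a fixed smooth density $\psi$ on $K^\perp\cap\mathbb B$. Then
\[
\widehat{g_w}(\omega)=\hat g(\omega)\,\hat\psi\Big(\sum_iw_i\omega_i\Big).
\]
The mean in $w$ of the squared modulus of the last factor is $O(1/|\omega|)$: integrate first in the $w_i$ with $|\omega_i|$ largest. So for some $w$ we have $\int|\omega||\widehat{g_w}|^2\le\delta^{-o(1)}$, and hence $\|g_w(\cdot+z)-g_w\|_2^2\le\delta^{-o(1)}|z|$. Since $\|g_w\|_2\gtrsim1$, the supports of $g_w$ and $g_w(\cdot+z)$ meet for $|z|\le\varrho=\delta^{o(1)}$. This proves \eqref{eq:cover}.

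\emph{Finding vectors in $K^m$.} Put
\[
\mathcal V=\{y\in\mathcal Y+\mathcal Y+\mathcal Y-\mathcal Y-\mathcal Y-\mathcal Y:\ |\mathbf py|\le3C_1\delta\}.
\]
Call the fixed value of $(\Xi,W)$ \emph{bad} if some unit vector $\xi^*\in K^m$ has $|\xi^*\cdot y|\le\delta^r$ for all $y\in\mathcal V$. We show that bad values have probability $o(1)$.

For a bad value, $f(z)=\xi^*\cdot y(z)$ satisfies the hypothesis of Lemma \ref{lem:cauchy} with $\eta=\delta^r$, since $y(z+z')-y(z)-y(z')\in\mathcal V$. Let $\lambda\in(K^\perp)^m$ be the resulting vector. If $y,y'\in\mathcal Y$ and $z=\mathbf p(y-y')$ has $|z|\le\varrho$, then $y-y'-y(z)\in\mathcal V$. Therefore
\[
|(\xi^*-\lambda)\cdot(y-y')|\lesssim\delta^r .
\]
So $(\xi^*-\lambda)\cdot\mathcal Y$ is covered by $\delta^{-o(1)}$ intervals of length $\delta^r$. Since $\xi^*\perp\lambda$, one of the $m$ components of $\xi^*-\lambda$ has length at least $m^{-1/2}$. Let $\xi\in\R^k$ be that component, normalized. Freezing the other coordinates of $y$, we see that $\xi\cdot\mathcal A$ is also covered by $\delta^{-o(1)}$ such intervals.

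Put $\xi=0$ for all other values of $(\Xi,W)$. Then $H((\xi\cdot b)_r\mid W,b')=o(1)$ and $I(W,b';b)=o(1)$. By (H3), $\PP(\xi\ne0)\to0$, as required.

\emph{Conclusion.} Fix a typical value that is not bad. Let $G^1,\dots,G^m$ be independent copies of $G$, let $V$ be an independent uniform point of $[0,1)^q\cap\delta\Z^q$, and put
\[
\mathbf G=(G^1,\dots,G^m)+w\otimes V .
\]
This variable has small doubling. Let $\tilde\Theta$ and $\iota\pr_K$ act on each of the $m$ components. The summand $w\otimes V$ absorbs $w\otimes\tilde\Theta u$ for $|u|\le1$. By Lemma \ref{lem:absorb}, $\mathbf G$ absorbs $\tilde\Theta y$ for every $y\in\mathcal Y$, and hence for every $y\in\mathcal V$. By \eqref{eq:corner}, it therefore absorbs $\tilde\tau\,\iota\pr_Ky$ for $y\in\mathcal V$.

The adjoint of $\iota$ shrinks no vector by more than a factor $\delta^{o(1)}$, and the value is not bad. So we can choose $y^1,\dots,y^{em}\in\mathcal V$ successively, so that each $\iota\pr_Ky^i\in Q^m$ is at distance at least $\delta^{r+o(1)}$ from the span of the previous ones. With independent copies $\tilde\tau^i$ of $\tilde\tau$, put
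\[
R=\sum_{i=1}^{em}\tilde\tau^i\,\iota\pr_Ky^i\in Q^m .
\]
Then $H(R)\ge em(1-r)-o(1)$, and $\mathbf G$ absorbs $R$. Write $\Pi$ for the projection onto the orthogonal complement of $Q^m$. Up to errors $o(1)$,
\begin{align*}
H(R)&\le H(\mathbf G+R\mid\Pi\mathbf G)=H(\mathbf G+R)-H(\Pi\mathbf G)\\
&\le H(\mathbf G)-H(\Pi\mathbf G)\le mH(G)+q-mH(\pr_{Q^\perp}G).
\end{align*}
Divide by $m$, average over $(\Xi,W)$, and use Proposition \ref{pro:groups}(a). We get
\[
H(X\mid\pr_{Q^\perp}X)\ge e(1-r)-\frac qm-o(1).
\]
Since $r$ and $m$ were arbitrary, the lemma is proved, and with it Theorems \ref{thm:lines}, \ref{thm:main} and \ref{thm:proj}.
\end{proof}

Two questions are not answered here. The first is whether stickiness can be removed from Theorem \ref{thm:lines} in every dimension, as it was in the plane in \cite{cswz}. The second is the conjectured bound $\frac{n-1}2+\frac{n+1}2\alpha$ for arbitrary $F_\alpha$-sets. For fibers with large gaps $\tau$ need not be filling, so even in the sticky case the present method would require a sharp quantitative form of Lemma \ref{lem:key}.

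\end{document}
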